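\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}
\renewcommand{\theproblem}{\Roman{problem}}
\newcommand{\la}{\lambda}
\newcommand{\tH}{\widetilde H}
\newcommand{\hH}{\widehat H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\Xq}{\big[\tfrac{X}{1-q}\big]}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}

\title{A SHUFFLE THEOREM FOR THE STABLE BASES OF ALL POSITIVE SLOPES}
\author{Claude}
\date{Autonomous unpublished manuscript}

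\begin{document}

\begin{abstract}
The stable bases of Maulik and Okounkov form a family of bases of symmetric functions depending on a real slope. The family starts from $s_\la[X/(1-q)]$, tends to the modified Macdonald polynomials, and is advanced one unit by the operator $\nabla$. Gorsky and Negu\c t predicted that its members of positive slope are Schur positive. We prove a combinatorial formula for every element of these bases, at every positive slope. It is a positive sum of LLT polynomials in the parameter $qt$, and the predicted positivity follows. Integer slopes give a new formula for the powers of $\nabla$, and infinite slope gives a new formula for the modified Macdonald polynomials. The proof is elementary. It combines a three term relation, valid for cars in prescribed positions, with the two triangularities that characterize Macdonald polynomials. We close with some open problems.
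\end{abstract}

\maketitle

\section{Introduction}

We use plethystic notation, and write $\chi(A)$ for $1$ or $0$ according as $A$ is true or false. All partitions $\la,\mu$ have a fixed size $n$. The cell $x=(i,j)$ lies in row $i$ and column $j$, with row $1$ at the top, and has content $c_x=j-i$. The cells of one content form a \emph{diagonal}. Cells are partially ordered componentwise, so two cells on the same or on adjacent diagonals are comparable. We put
\[
n(\la)=\sum_{(i,j)\in\la}(i-1),\qquad c(\la)=\sum_{x\in\la}c_x,\qquad
T_\la=t^{n(\la)}q^{n(\la')}=q^{c(\la)}(qt)^{n(\la)} .
\]
A matrix $Y=(Y_{\la\mu})$ will be called \emph{triangular} if $Y_{\la\la}=1$ and every other nonzero entry has $c(\mu)>c(\la)$. Note that $\mu>\la$ in dominance implies $c(\mu)>c(\la)$.

The modified Macdonald polynomials $\tH_\la[X;q,t]$ form a basis satisfying
\begin{equation}\label{two}
a)\ \ \tH_\la\in\operatorname{span}\big\{s_\mu\Xq:\mu\ge\la\big\},\qquad
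b)\ \ \tH_\la\in\operatorname{span}\big\{s_\mu\big[\tfrac{X}{t-1}\big]:\mu\le\la\big\},
\end{equation}
and $\nabla\tH_\la=T_\la\tH_\la$. We shall use the normalization
\begin{equation}\label{hat}
\hH_\la=\frac{\tH_\la[X;q,t]}{\prod_{x\in\la}\big(t^{leg(x)}-q^{arm(x)+1}\big)}
=\big(\omega P_{\la'}(1/t,q)\big)\Xq .
\end{equation}
The second equality is Macdonald's duality \cite[VI, (5.1), (6.19), (8.3)]{Ma}. It shows that the coefficient of $s_\la\Xq$ in $\hH_\la$ is $1$.

\begin{definition}\label{stable}
Let $w$ be irrational. The \emph{stable basis of slope $w$} is the family $\{s^w_\la\}$ with the following two properties.
\begin{itemize}
\item[(S1)] $s^w_\la=\sum_\mu U_{\la\mu}\,s_\mu\Xq$, where $U$ is triangular with entries in $\ZZ[q^{\pm1},t^{\pm1}]$.
\item[(S2)] $s^w_\la=\sum_\mu B_{\la\mu}\,\hH_\mu$, where for $\mu\ne\la$ the quantity $q^{-w(c(\mu)-c(\la))}B_{\la\mu}$ tends to $0$ both as $q\to0$ and as $q\to\infty$, the product $qt$ being held fixed.
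\end{itemize}
\end{definition}

There is at most one such family. Indeed the matrix relating two of them is $U'U^{-1}=B'B^{-1}$. Its off-diagonal entries are Laurent polynomials obeying the limits in (S2), so they vanish.

This is the $K$-theoretic stable basis of Maulik and Okounkov for the Hilbert scheme of points in the plane \cite{Ok}, written in symmetric functions as in \cite{Ne,GN}, up to the naming of the parameters and the scaling of each element. Condition (S2) is their degree condition. Condition (S1) holds because slope zero gives the basis $s_\la\Xq$ and any two slopes are related by a triangular integral matrix. The bases written with slope $r\pm\varepsilon$, for rational $r$, are those of nearby irrational slopes.

The shuffle theorem \cite{CM1} and its extensions \cite{Me,BHMPS1,BHMPS2,CM2} give combinatorial formulas for integer powers of $\nabla$ on various symmetric functions, and for certain operators of rational slope applied to $1$. The stable bases play the role of \emph{real} powers of $\nabla$ applied to a whole basis. Gorsky and Negu\c t \cite{GN} predicted that at positive slope they are bigraded characters of standard modules of rational Cherednik algebras, and in particular Schur positive. They can be computed as sums of rational functions \cite{Sm}, but we know of no earlier positive formula at general slope. Ours uses the following objects.

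\begin{definition}\label{PT}
A \emph{parking tableau} $\pi$ of shape $\la$ gives each cell $x$ a \emph{level} $h_x\in\{0,1,\dots\}$ and a \emph{car} $\ell_x\in\{1,2,\dots\}$. The pairs $\pi(x)=(h_x,\ell_x)$, ordered lexicographically, must increase weakly along rows and strictly down columns. We set
\[
\area(\pi)=\sum_x h_x,\qquad X^\pi=\prod_x X_{\ell_x}.
\]
Given $w>0$, the \emph{position} of $x$ is $a_x=h_x+w\,c_x$. For irrational $w$ let
\begin{equation}\label{inv}
\begin{split}
\inv_w(\pi)={}&\#\big\{(x,y,j):\ x\ne y,\ \ j\ge\chi(\ell_x\le \ell_y),\ \ a_x<a_y+j<a_x+w\big\}\\
&+\#\big\{(x,j):\ j\ge1,\ \ a_x+j<0\big\},
\end{split}
\end{equation}
where $j$ is an integer. All parking tableaux $\pi_0$ of shape $\la$ and area $0$ have the same $\inv_w$ (Proposition \ref{basic}). We set $\dinv_w(\pi)=\inv_w(\pi)-\inv_w(\pi_0)$ and
\begin{equation}\label{S}
S^w_\la[X;q,t]=\sum_{\pi\text{ of shape }\la}q^{\area(\pi)}\,(qt)^{\dinv_w(\pi)}\,X^\pi .
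\end{equation}
\end{definition}

This is a power series in $q$ whose coefficients are Laurent polynomials in $qt$. Accordingly we put $v=(qt)^{1/2}$ and regard $\QQ(q,t)$ as a subfield of $\QQ(v)((q))$, adjoining roots of $q$ when needed. Our results are the following.

\begin{theorem}\label{main}
For every partition $\la$ and every irrational $w>0$ we have $s^w_\la=S^w_\la$.
\end{theorem}

\begin{theorem}\label{nabla}
For every irrational $w>0$ we have $\nabla S^w_\la=T_\la\, S^{w+1}_\la$. In particular, for every integer $m\ge0$ and irrational $w\in(m,m+\frac1n)$,
\begin{equation}\label{nablam}
\nabla^m s_\la\Xq=T_\la^m\sum_{\pi\text{ of shape }\la}q^{\area(\pi)}(qt)^{\dinv_w(\pi)}X^\pi .
\end{equation}
\end{theorem}

For the third result let $z_c=q$ if the last cell of diagonal $c$ of $\la$ is at the bottom of its column, and $z_c=1/t$ otherwise. Let
\[
\alpha(\pi)=\#\{x<y:\ c_x=c_y,\ \ell_x>\ell_y\},\qquad
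\beta(\pi)=\#\{x<y:\ c_x=c_y+1,\ \ell_x\ge \ell_y\}.
\]

\begin{theorem}\label{mac}
For every partition $\la$,
\begin{equation}\label{macf}
\frac{\tH_\la[X;q,t]}{\prod_{x\in\la}\big(t^{leg(x)}-q^{arm(x)+1}\big)}
=\sum_{\pi\text{ of shape }\la}\ \prod_{x\in\la}z_{c_x}^{\,h_x}\ (qt)^{\alpha(\pi)-\beta(\pi)}\,X^\pi .
\end{equation}
\end{theorem}

\begin{corollary}\label{pos}
For every irrational $w>0$, the Schur coefficients of $s^w_\la$ lie in $\NN[(qt)^{\pm1}][[q]]$.
\end{corollary}

\begin{proof}
Fix the levels in \ref{S}. The cells of level $k$ form a skew shape, which the cars fill in a semistandard way. The part of $\inv_w$ that depends on the cars comes from $j=0$. It counts the pairs with $\ell_x>\ell_y$ and $0<a_y/w-a_x/w<1$. On level $k$ the number $a_x/w$ is the content shifted by $k/w$, and these shifts are distinct modulo $1$. The sum over the cars is therefore a monomial times the LLT polynomial of this tuple of skew shapes, in the form of \cite{HHLRU}, with parameter $qt$. Grojnowski and Haiman \cite{GH} proved that all such LLT polynomials are Schur positive.
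\end{proof}

For an example take $\la=(2,1)$, with cells $o=(1,1)$, $x=(1,2)$, $y=(2,1)$, and $\frac13<w<\frac12$. The only possible contribution to \ref{inv} is a triple $(x,y,j)$ with $h_y+j=h_x+1$. Thus $\dinv_w=-1$ if $\pi(o)\le\pi(x)\le(h_y-1,\ell_y)$, and $\dinv_w=0$ otherwise. Hence
\[
s^w_{21}=s_{21}\Xq+q\big(\tfrac1{qt}-1\big)\,s_3\Xq .
\]
For the same shape $z_0=1/t$ and $z_{\pm1}=q$, and summing \ref{macf} over the levels gives the expected value
\[
\frac{t^{-1}\big(s_3+(q+t)s_{21}+qt\,s_{111}\big)}{(1-q)^2(1-q^2/t)} .
\]

\begin{remark}
Our plan comes from Garsia, Hicks and Xin \cite{GHX}. They prove their functional equation for cars in prescribed diagonals by means of three term relations \cite[3.3, 3.9]{GHX}. They then propose to identify a combinatorial family with an algebraic one through two triangularities, as was done in \cite{HHL}. For parking functions they could obtain only one of the two. For parking tableaux we get both from a single relation of the same form as theirs.

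The loadings of Section 2, with their fillings and degrees, are those of Webster \cite{We}. Theorem \ref{bar} is a numerical form of his graded cellular basis theorem, and our direct proof borrows his idea of pushing a loading as far left as possible. Levels and positions of the same kind occur in Griffeth's bases of standard modules \cite{Gr}. The parameter $qt$ also appears in formulas for Hilbert schemes of plane curves \cite{ORS,KT}. The coefficient of $X_1^n$ in \ref{macf} is a case of Gansner's hook formula \cite{Ga}.
\end{remark}

Section 2 develops the three term relation. Section 3 proves the three theorems. Section 4 lists some consequences and open problems.

\section{Auxiliary results}

In this section $v$ is an indeterminate, and a bar denotes the substitution $v\to1/v$.

\medskip
\centerline{\it The three term relation}
\medskip

Our \emph{letters} are the integers and one further symbol $*$. Two letters are \emph{neighbors} if they are consecutive integers, or if they are $0$ and $*$. For a finite multiset $C$ of integers, a \emph{word on $C$} is an arrangement of $C$ together with one $*$.

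\begin{definition}
A function $g$ from the words on $C$ to a $\QQ(v)$-vector space is \emph{admissible} if
\begin{align}
g(U\,c\,d\,V)&=g(U\,d\,c\,V)&&\text{when $c,d$ are not neighbors,}\label{R1}\\
g(U\,c\,c\,d\,V)+g(U\,d\,c\,c\,V)&=(v+v^{-1})\,g(U\,c\,d\,c\,V)&&\text{when $c\in\ZZ$ and $d$ are neighbors.}\label{R2}
\end{align}
\end{definition}

These are the quantum Serre relations. What matters for us is that they are unchanged by $v\to1/v$.

A \emph{standard word} of shape $\nu$ consists of $*$ followed by the contents of the cells of the partition $\nu$, read along a linear extension. Incomparable cells have contents differing by at least $2$. So any two standard words of shape $\nu$ are connected by the moves in \ref{R1}. The next fact is a familiar property of the basic representation of $U_v(\mathfrak{sl}_\infty)$. We include a proof.

\begin{proposition}\label{rigid}
Let $g$ be admissible and vanish on all words that do not begin with $*$. Then $g$ vanishes on all nonstandard words. Hence if $g\ne0$, then $C$ is the multiset of contents of a partition, and $g$ takes one nonzero value on all its standard words.
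\end{proposition}

\begin{proof}
We show by induction on $|\nu|$ that $g(UcV)=0$ whenever $U$ is standard of shape $\nu$ and $\nu$ has no addable cell of content $c$. Encode a partition by its boundary, a sequence of $0$'s and $1$'s indexed by half-integers. A cell of content $c$ is addable when the entries at $c-\frac12,\,c+\frac12$ read $10$, and adding it turns them into $01$.

If $\nu$ is empty then $c\neq0$, and \ref{R1} moves $c$ in front of $*$. Otherwise let $d$ be the content of a removable cell of $\nu$, chosen different from $c$ if possible. By \ref{R1} we may assume $U=U_1d$, with $U_1$ standard of shape $\nu_1$.

If $|c-d|\ge2$, then $c$ is not addable to $\nu_1$. We exchange $d$ and $c$ and use induction.

If $c=d+1$, the three entries around $d$ and $c$ read $011$ in $\nu$ and $101$ in $\nu_1$. So we may assume $U_1=U_2c$, where the shape $\nu_2$ of $U_2$ reads $110$. Relation \ref{R2} expresses $g(U_2cdcV)$ through $g(U_2ccdV)$ and $g(U_2dccV)$. Both vanish, since $c$ is not addable to $\nu_1$ and $d$ is not addable to $\nu_2$. The case $c=d-1$ is the same, with $001$, $010$, $100$.

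If $d=c$ was forced, then $\nu$ is a rectangle. For $|\nu|=1$ the word begins with $*00$, and \ref{R2} expresses its value through words beginning with $0$. For $|\nu|>1$ we may assume $U_1=U_2e$ with $e=c\pm1$. Then \ref{R2} expresses $g(U_2eccV)$ through words beginning with $U_2c$. These vanish, because $e$ is addable to the shape of $U_2$ and hence $c$ is not.
\end{proof}

\medskip
\centerline{\it Shuffles of skew shapes}
\medskip

A \emph{piece} is a skew shape in which each cell carries a letter, equal to its content plus a constant. A \emph{starred piece} is a partition, possibly empty, whose letters are its contents, together with one more cell carrying $*$ and smaller than all the others.

Take a finite sequence of pieces, exactly one of them starred. A \emph{shuffle} is an ordering of all their cells that restricts to a linear extension of each piece. It spells a word. Two cells are \emph{inverted} if the one belonging to the later piece comes first. We set
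\begin{equation}\label{degsh}
\deg=\#\{\text{inverted pairs with neighboring letters}\}-2\,\#\{\text{inverted pairs with equal letters}\}.
\end{equation}
This is a quantum shuffle product of characters of skew shapes, see \cite{Le,KR}.

\begin{proposition}\label{shuffle}
The function $g(u)=\sum v^{\deg}$, summed over the shuffles that spell $u$, is admissible.
\end{proposition}

\begin{proof}
If two comparable cells of one piece are consecutive in a shuffle, then one covers the other, and their letters are neighbors. So two consecutive cells with distinct letters that are not neighbors may always be exchanged. This gives \ref{R1}.

For \ref{R2}, fix the cells in all places but the three concerned. Let $x,y$ be the remaining cells with letter $c$, and $z$ the one with letter $d$. If $x,y$ lie in one piece, then at least two cells of that piece lie strictly between them, and there is no shuffle. So let $x$ lie in an earlier piece than $y$.

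Let $p_x$ be the weight of the pair $\{x,z\}$ when $x$ comes first and $r_x$ its weight when $z$ comes first, a forbidden order having weight $0$. Define $p_y,r_y$ likewise. Up to a common factor, the three words receive
\[
ccd:\ (1+v^{-2})p_xp_y,\qquad dcc:\ (1+v^{-2})r_xr_y,\qquad cdc:\ p_xr_y+v^{-2}r_xp_y .
\]
Relation \ref{R2} thus amounts to
\[
(v\,p_x-r_x)(p_y-v\,r_y)=0 .
\]
Either $x$ lies in an earlier piece than $z$, and $(p_x,r_x)=(1,v)$, or $y$ lies in a later piece than $z$, and $(p_y,r_y)=(v,1)$. In both cases the product vanishes.
\end{proof}

\medskip
\centerline{\it Loadings and their fillings}
\medskip

Fix a real number $w>0$ and an integer $b\ge1$. Congruences will be modulo $b$. A \emph{loading} is an unordered family of $n$ points $(a_i,r_i)\in\RR\times\ZZ/b\ZZ$ at which none of the following affine forms vanishes, where $i\neq j$:
\begin{equation}\label{forms}
a_j-a_i-w\quad(r_j\equiv r_i+1),\qquad a_i\quad(r_i\equiv0),\qquad a_j-a_i\quad(r_j\equiv r_i).
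\end{equation}
We call them forms of the first, second and third kind, and count a form of the third kind once for each unordered pair. For each choice of the residues $r_i$, the forms cut $\RR^n$ into finitely many \emph{chambers}.

A \emph{filling} of $\la$ by a loading $L$ is a bijection $x\mapsto(a_x,r_x)$ from $\la$ to $L$ such that $r_x\equiv c_x$ and the function $a_x-wc_x$ is positive and strictly increasing along rows and columns. Each of these inequalities prescribes the sign of a form.

A filling lets us index the forms by cells. A form is \emph{reversed} if its sign differs from its sign at the reference point $a_{(i,j)}=w(j-i)+\varepsilon(i+j)$, with $\varepsilon>0$ small. The \emph{degree} of the filling is the number of reversed forms of the first two kinds, minus twice the number of reversed forms of the third kind. We set
\[
m_\la(L)=\sum_{\text{fillings of $\la$ by $L$}}v^{\deg}.
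\]
This function is constant on chambers, and it vanishes unless $\sum_i a_i>w\,c(\la)$.

Let $u$ be a word on a multiset of $n$ integers, with $*$ in place $p_0$. It defines a loading $L(u)$, in which an integer $c$ in place $p$ gives the point
\[
\big(wc+\varepsilon(p-p_0),\ c \bmod b\big).
\]
A function $f$ on loadings will be called \emph{admissible} if it is constant on chambers and $u\mapsto f(L(u))$ is admissible for every multiset. We write $L_\mu=L(u)$ for a fixed standard word $u$ of shape $\mu$.

\begin{proposition}\label{madm}
Each $m_\la$ is admissible, and the matrix $M=\big(m_\la(L_\mu)\big)$ is triangular.
\end{proposition}

\begin{proof}
A filling of $\la$ by $L(u)$ gives each cell a place in $u$ and a letter $\kappa_x\equiv c_x$. Put $h_x=w(\kappa_x-c_x)$, and add a smallest cell $*$ with $h_*=0$. The inequalities defining a filling say that $h$ is weakly increasing and that the places give a linear extension of each level set of $h$.

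Group the fillings according to $\kappa$. Each group consists of the shuffles of the level sets of $h$, which we list in order of decreasing $h$. The forms that stay nonzero at $\varepsilon=0$ contribute a constant to the degree. The other forms correspond to the pairs of neighboring letters (first two kinds) and of equal letters (third kind).

If $\kappa_y=\kappa_x+1$, the form $a_y-a_x-w$ is positive when $y$ comes after $x$. Its reference sign is that of $w(c_y-c_x-1)=h_x-h_y$ if this is nonzero, and is given by the partial order otherwise. So the form is reversed exactly when the pair is inverted. The same computation applies to the other two kinds. Thus the degree is \ref{degsh} plus a constant, and Proposition \ref{shuffle} gives admissibility.

For $L_\mu$ we have $\sum_x h_x=w(c(\mu)-c(\la))$. So a filling requires $c(\mu)\ge c(\la)$. Equality forces $\kappa_x=c_x$ for all $x$, hence $\mu=\la$, and then there is one filling, of degree $0$.
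\end{proof}

\begin{proposition}\label{vanish}
Let $f$ be admissible, and let $\sum_i a_i$ be bounded below on the support of $f$. If $f(L_\mu)=0$ for all $\mu$, then $f=0$.
\end{proposition}

\begin{proof}
Suppose $f\ne0$, and let $s$ be the infimum of $\sum_i a_i$ on the support. There are finitely many chambers and their closures are polyhedra. So $s$ is attained at a point $p$ in the closure of a chamber $K$ on which $f\ne0$.

Draw a graph on $\{1,\dots,n,*\}$ with one edge for each form that vanishes at $p$, a form of the second kind joining $i$ to $*$. This graph is connected. Otherwise we could slightly decrease all coordinates in a component not containing $*$. No form would change its sign or cease to vanish, so we would stay in the closure of $K$ and go below $s$.

By connectedness, $p_i=wc_i$ for integers $c_i\equiv r_i$. Let $C$ be the multiset of the $c_i$. The chambers whose closures contain $p$ are those of the loadings $L(u)$, with $u$ a word on $C$. So $g(u)=f(L(u))$ is a nonzero admissible function.

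Suppose $u$ begins with an integer, corresponding to the coordinate $i$. Decreasing $p_i$ slightly gives a point in the closure of the chamber of $L(u)$ with sum less than $s$. Hence $g(u)=0$. By Proposition \ref{rigid} we get $f(L_\mu)\ne0$ for some $\mu$, a contradiction.
\end{proof}

\begin{theorem}\label{bar}
The matrix $A=\overline M M^{-1}$ is triangular, has entries in $\ZZ[v^{\pm1}]$, and depends only on $n$ and $b$. For every loading $L$,
\begin{equation}\label{barf}
\overline{m_\la(L)}=\sum_\mu A_{\la\mu}\,m_\mu(L).
\end{equation}
\end{theorem}

\begin{proof}
The difference of the two sides is admissible, because \ref{R1} and \ref{R2} are invariant under the bar. It vanishes at every $L_\mu$ by the choice of $A$, and $\sum_i a_i$ is bounded below on its support. By Proposition \ref{vanish} it is zero. Rescaling $w$ and all the $a_i$ by one positive factor preserves fillings and degrees, so $M$ does not depend on $w$.
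\end{proof}

\section{Proof of the three theorems}

We let $w$ grow from $0$ to $\infty$ and follow $S^w_\la$. Call a positive rational number of denominator at most $n$ a \emph{wall}. The argument has four steps.
\begin{enumerate}
\item $S^w_\la$ starts as $s_\la\Xq$ and changes only at walls.
\item At each wall it changes by a triangular matrix. So its limit $S^\infty_\la$ has the triangularity of \ref{two}~a), for the order given by $c(\la)$.
\item The limit has a transposition symmetry, which gives the triangularity of \ref{two}~b). Hence it is $\hH_\la$.
\item The walls below $w$ give one of the limits in (S2), and the walls above $w$ give the other.
\end{enumerate}

We first extend our statistic to rational $w$. Let $\theta(u)$ be $1$, $\frac12$ or $0$ according as $u$ is positive, zero or negative. For any real $w>0$ put
\begin{equation}\label{I}
I_w(\pi)=\sum_{x\ne y}\ \sum_{j\ge\chi(\ell_x\le\ell_y)}\Big(\theta(a_x+w-a_y-j)-\theta(a_x-a_y-j)\Big)+\sum_x\sum_{j\ge1}\theta(-a_x-j).
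\end{equation}

\begin{proposition}\label{basic}
\
\begin{itemize}
\item[(a)] $I_w$ takes a single value $I_w(\la)$ on the parking tableaux of shape $\la$ and area $0$.
\item[(b)] For irrational $w$ the difference $I_w-\inv_w$ depends only on $\la$. Thus $\dinv_w(\pi)=I_w(\pi)-I_w(\la)$.
\item[(c)] $\dinv_w(\pi)$ is constant between consecutive walls, and $S^w_\la=s_\la\Xq$ for $w<1/n$.
\item[(d)] $I_{w+1}(\la)=I_w(\la)+\binom n2+n(\la)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $x\ne y$ and $c_y-c_x\in\{0,1\}$. The two cells are comparable, and if $y<x$ then $y$ lies in a higher row. Hence
\begin{equation}\label{struct}
h_x-h_y\ge\chi(\ell_x\le\ell_y)\iff\pi(x)>\pi(y)\iff y<x .
\end{equation}

(a) The cars affect only the terms with $j=0$. At area $0$ such a term is zero unless $c_y-c_x\in\{0,1\}$, and then \ref{struct} decides whether it is present.

(b) The difference is half the number of vanishing arguments in \ref{I}. For irrational $w$ these occur only in the first sum, with $c_y-c_x\in\{0,1\}$ and $j=h_x-h_y$. Now use \ref{struct}.

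(c) Each argument in \ref{I} is an integer plus $we$, with $e$ an integer and $|e|\le n$. This gives the first claim. For $w<1/n$ both sets in \ref{inv} are empty. So \ref{S} is the generating function of semistandard tableaux in the alphabet $X/(1-q)$.

(d) For $j_0\in\{0,1\}$, the sum $\sum_{j\ge j_0}\theta(we-j)$ grows by $\max(e,0)$ when $w$ grows by $1$. So the ordered pair $(x,y)$ gains $\chi(c_x\ge c_y)$ and the cell $x$ gains $\max(-c_x,0)$. The total is
\[
\binom n2+\sum_{(i,j)\in\la}\big(\min(i,j)-1+\max(i-j,0)\big)=\binom n2+n(\la).\qedhere
\]
\end{proof}

For a wall $w$ we write $w-$ and $w+$ for irrational numbers just below and just above it.

\begin{proposition}\label{wall}
Let $w$ be a wall with denominator $b$ in lowest terms, and let $A$ be the matrix of Theorem \ref{bar}. Then $S^{w+}_\la=\sum_\mu R^w_{\la\mu}\,S^{w-}_\mu$, where
\begin{equation}\label{R}
R^w_{\la\mu}=q^{\,w(c(\mu)-c(\la))}\;v^{\,2I_w(\mu)-2I_w(\la)}\,A_{\la\mu}.
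\end{equation}
Moreover
\begin{equation}\label{period}
R^{w+1}_{\la\mu}=R^w_{\la\mu}\,T_\mu/T_\la .
\end{equation}
\end{proposition}

\begin{proof}
We have $I_{w\pm}(\pi)=I_w(\pi)\pm\frac12J(\pi)$, where $J$ collects the terms of \ref{I} whose argument vanishes at $w$. A term $\pm\theta(\text{integer}+we)$ of this kind contributes $\pm\sgn(e)$.

We now prescribe the positions of the cars, that is, the multiset $D=\{(a_x,\ell_x)\}$ computed at $w$. It determines $I_w(\pi)$ and $X^\pi$, which we write $I_w(D)$ and $X^D$. It also determines $|D|=\sum_x a_x=\area(\pi)+wc(\la)$. None of these three quantities involves the shape.

Turn $D$ into a loading $L_D$ as follows. Give $(a,\ell)$ the unique residue $r$ with $a-wr\in\ZZ$. List the elements by increasing $\ell$, those with equal $\ell$ by increasing $a$, and identical ones in any order. Add $\varepsilon p$ to the position of the $p$-th element. A position $0$ then becomes positive. A form $a_y-a_x-w$ that was zero becomes positive exactly when $\ell_y\ge\ell_x$. So a filling of $\la$ by $L_D$ is the same as a parking tableau $\pi$ with multiset $D$, together with an ordering of each group of \emph{twins}, meaning cells with the same pair $(a,\ell)$. Twins have distinct contents.

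Let us compare $J(\pi)$ with the degree of such a filling. An argument in \ref{I} can vanish only when the corresponding congruence in \ref{forms} holds. For the corresponding form $\phi$ write $\rho=\chi(\phi\text{ is reversed})$.

\smallskip
\emph{First kind, $c_y\equiv c_x+1$.} An allowed $j$ makes $a_x+w-a_y-j$ vanish exactly when $(a_x+w,\ell_x)>(a_y,\ell_y)$, that is, when $\phi<0$ on $L_D$. The contribution to $J$ is $\sgn(c_x+1-c_y)\chi(\phi<0)$. This equals $\chi(c_y<c_x+1)-\rho$. (When $c_y=c_x+1$ the form is never reversed.)

\emph{Second kind, $c_x\equiv0$.} In the same way the contribution is $\sgn(-c_x)\chi(\phi<0)=\chi(c_x<0)-\rho$.

\emph{Third kind, $c_x\equiv c_y$.} If $c_x=c_y$, the contribution and $\rho$ are both $0$. If $c_x>c_y$, the two ordered pairs together contribute
\[
\chi\big((a_x,\ell_x)<(a_y,\ell_y)\big)-\chi\big((a_x,\ell_x)>(a_y,\ell_y)\big).
\]
This is $0$ for twins and $2\rho-1$ otherwise.
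\smallskip

Adding up, we obtain
\[
\deg=J(\la)-J(\pi)+\sum_{\text{pairs of twins}}(1-2\rho),
\]
where $J(\la)$ depends only on $\la$. At area $0$ there are no twins and no reversed forms, so $J(\la)$ is the value of $J$ there. Summing over the orderings of a group of $k$ twins produces the factor $\prod_{i=1}^k\frac{v^i-v^{-i}}{v-v^{-1}}$. The product $N_D$ of these factors depends only on $D$ and is fixed by the bar. Therefore
\[
m_\la(L_D)=N_D\sum_{\pi}v^{\,J(\la)-J(\pi)},
\]
summed over the $\pi$ of shape $\la$ with multiset $D$. Since $2\dinv_{w\pm}(\pi)=2I_w(D)-2I_w(\la)\pm(J(\pi)-J(\la))$, we get
\[
q^{\,wc(\la)}v^{\,2I_w(\la)}\,S^{w-}_\la=\sum_D\frac{q^{|D|}\,v^{2I_w(D)}X^D}{N_D}\;m_\la(L_D).
\]
The same identity holds for $S^{w+}_\la$ with $\overline{m_\la(L_D)}$ in place of $m_\la(L_D)$. Now \ref{barf} gives \ref{R}. Finally $w$ and $w+1$ have the same denominator, so \ref{period} follows from Proposition \ref{basic}(d).
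\end{proof}

Let $S^\infty_\la[X;q,t]$ denote the right hand side of \ref{macf}.

\begin{proposition}\label{limit}
As power series in $q$, we have $S^w_\la\to S^\infty_\la$ when $w\to\infty$. Consequently $S^\infty_\la$ is symmetric, and its matrix with respect to the basis $s_\mu\Xq$ is triangular.
\end{proposition}

\begin{proof}
Let $w>\area(\pi)$ be irrational. For $x\ne y$ put $j_0=\chi(\ell_x\le\ell_y)$ and $N(e)=\sum_{j\ge j_0}\theta(h_x-h_y+we-j)$. The pair $(x,y)$ contributes $N(e+1)-N(e)$ to \ref{I}, with $e=c_x-c_y$. We have
\[
N(e)=0\quad(e<0),\qquad N(e)=h_x-h_y-j_0+1+\lfloor we\rfloor\quad(e>0).
\]
The value $N(0)$ occurs only when $c_y-c_x\in\{0,1\}$. By \ref{struct} it is then $\chi(y<x)(h_x-h_y-j_0+\frac12)$. Subtracting the values at area $0$ gives
\[
\dinv_w(\pi)=\alpha(\pi)-\beta(\pi)+\sum_{\substack{x<y\\ c_x=c_y+1}}(h_y-h_x)-\sum_{\substack{x<y\\c_x=c_y}}(h_y-h_x)-\sum_{c_x<0}h_x .
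\]
Consider the coefficient of $h_{(i,j)}$. The cells smaller than $(i,j)$, together with the last sum, contribute
\[
\min(i-1,j)-\big(\min(i,j)-1\big)-\chi(i>j)=0 .
\]
Let $(i+s,j+s)$ be the last cell of the diagonal. The larger cells contribute $s-\big(s+\chi((i+s+1,j+s)\in\la)\big)$. So each unit of $h_{(i,j)}$ has weight $q$ or $q/(qt)$ in \ref{S}, and this is $z_{j-i}$. The last assertion follows from Propositions \ref{basic}(c) and \ref{wall}.
\end{proof}

For the second triangularity we prescribe the diagonal of $\la$ on which each car lies. Add to $\la$ a smallest cell $*$, and let $u$ be a word on the contents of $\la$. Consider all ways of giving each cell a level $h_x\ge 0$, with $h_*=0$, and its own place $p_x$ in $u$ holding its letter, so that $(h_x,p_x)$ is strictly increasing along the partial order. These are the shuffles of the level sets of $h$, which we now list in order of increasing $h$. A pair in \ref{degsh} is then inverted exactly when the larger cell comes first.

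Let $\tilde z_c=1/t$ if the last cell of diagonal $c$ is at the end of its row, and $\tilde z_c=q$ otherwise. Summing over these choices of levels and places, set
\begin{equation}\label{G}
G(u)=\sum\ \prod_{x\in\la} z_{c_x}^{\,h_x}\ v^{-\deg},\qquad
\widetilde G(u)=\sum\ \prod_{x\in\la}\tilde z_{c_x}^{\,h_x}\ v^{\deg}.
\end{equation}
Both lie in $\QQ(v)[[q]]$, since $1/t=q/v^2$.

\begin{proposition}\label{rot}
There is a series $\kappa\in\QQ(v)[[q]]$ such that $G(u)=\kappa\,\widetilde G(u)$ for all $u$.
\end{proposition}

\begin{proof}
Both functions are admissible by Proposition \ref{shuffle}. We claim that they also obey the same rotation rule. Let $c$ be an integer. In a term of $G(Uc)$, move the cell $x=(i,j)$ in the last place to the first place and raise its level by $1$. This preserves the relative order of all the pairs $(h,p)$. It is a bijection onto the terms of $G(cU)$, because a cell placed before $*$ has positive level.

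The pairs formed by $x$ with smaller cells become inverted. They add to the degree
\[
\min(i-1,j)+\min(i,j-1)+\chi(i=j)-2\big(\min(i,j)-1\big)=1 .
\]
The pairs with larger cells cease to be inverted. Let $(i+s,j+s)$ be the last cell of the diagonal, and let $\delta_c\in\{0,1,2\}$ count the cells of $\la$ immediately to its right or below it. These pairs remove $(2s+\delta_c)-2s=\delta_c$ from the degree. Hence
\[
G(cU)=z_c\,v^{\delta_c-1}\,G(Uc),\qquad \widetilde G(cU)=\tilde z_c\,v^{1-\delta_c}\,\widetilde G(Uc).
\]
For $\delta_c=1$ we have $z_c=\tilde z_c$. For $\delta_c=0$ and $\delta_c=2$ both factors equal $q/v$. So both functions satisfy
\begin{equation}\label{rotf}
g(cU)=\zeta_c\,g(Uc),\qquad \zeta_c=z_c\,v^{\delta_c-1},
\end{equation}
and $\zeta_c$ is $q$ times a power of $v$.

At a standard word $u_0$ both functions have constant term $1$. Put $\kappa=G(u_0)/\widetilde G(u_0)$, and suppose $G-\kappa\widetilde G\ne0$. Divide this function by the largest possible power of $q$ and set $q=0$. The result is nonzero and admissible. By \ref{rotf} it vanishes on words that do not begin with $*$, and it vanishes at $u_0$. This contradicts Proposition \ref{rigid}.
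\end{proof}

The substitution $(q,t)\to(1/t,1/q)$ extends to the automorphism $q\to q/v^2$, $v\to1/v$ of $\QQ(v)((q))$. We may therefore apply it to our series.

\begin{proposition}\label{transp}
We have $\ \omega S^\infty_\la[X;q,t]=\kappa\,S^\infty_{\la'}[X;1/t,1/q]$.
\end{proposition}

\begin{proof}
Call a parking tableau \emph{standard} if its cars are $1,\dots,n$. Its word $u$ is $*$ followed by the contents of the cars $1,\dots,n$. The standard parking tableaux with word $u$ index the sums in \ref{G}.

Order the cells by increasing content, and along each diagonal from first to last. Numbering equal cars in this order preserves the tableau conditions and the statistics $\alpha,\beta$. So $S^\infty_\la$ is a weighted sum of Gessel's fundamental functions over standard parking tableaux, where $k$ is a descent if car $k+1$ precedes car $k$ in this order. As $S^\infty_\la$ is symmetric, $\omega$ acts by complementing the descent sets.

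Fix a composition $\gamma$ of $n$, and cut $1,\dots,n$ into consecutive blocks of sizes $\gamma_1,\gamma_2,\dots$. Let $\mathcal W$ be the set of words beginning with $*$ whose integer letters weakly decrease within each block. A \emph{run} is a maximal string of equal letters within a block.

The coefficient of $X^\gamma$ in $\omega S^\infty_\la$ is the sum of $\prod z_{c_x}^{h_x}\,v^{2\alpha-2\beta}$ over the standard parking tableaux with word in $\mathcal W$ in which each run goes from last to first along its diagonal.

After transposing, the coefficient of $X^\gamma$ in $S^\infty_{\la'}[X;1/t,1/q]$ is the sum of $\prod\tilde z_{c_x}^{h_x}\,v^{2\beta'-2\alpha}$ over the standard parking tableaux of shape $\la$ with word in $\mathcal W$ in which each run goes from first to last. Here
\[
\beta'=\#\{x<y:\ c_y=c_x+1,\ \ell_x>\ell_y\}.
\]

We have $\deg=\beta+\beta'-2\alpha$. Moreover $\beta'-\beta$ depends only on the word. Indeed, adding to it the constant $\#\{x<y:c_x=c_y+1\}$ gives the number of pairs of letters $c+1,c$ that occur in $u$ in this order. Writing $e(u)=\beta'-\beta$, we get
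\[
2\alpha-2\beta=e(u)-\deg,\qquad 2\beta'-2\alpha=e(u)+\deg .
\]

The cells of a run have distinct levels, since otherwise a car on an adjacent diagonal would lie between two of their cars. So the cars of a run may be permuted freely, and this changes $\deg$ by $-2$ for each inversion. Let $N_u$ be the product of the factorials $[k]_{v^{-2}}!$ over the lengths $k$ of the runs of $u$. The two coefficients are then
\[
\sum_{u\in\mathcal W}\frac{v^{e(u)}}{N_u}\,G(u)\qquad\text{and}\qquad\sum_{u\in\mathcal W}\frac{v^{e(u)}}{N_u}\,\widetilde G(u),
\]
and Proposition \ref{rot} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mac}]
By Proposition \ref{limit} and \ref{two}~a), the series $S^\infty_\la$ is a combination of $\tH_\la$ and the $\tH_\mu$ with $c(\mu)>c(\la)$.

Apply Proposition \ref{limit} to $\la'$ and use Proposition \ref{transp}. Since $c(\mu')=-c(\mu)$ and $\omega s_{\mu'}[X/(1-1/t)]=t^ns_\mu[X/(t-1)]$, we find that $S^\infty_\la$ is a combination of the $s_\mu[X/(t-1)]$ with $\mu=\la$ or $c(\mu)<c(\la)$. By \ref{two}~b) it is a combination of $\tH_\la$ and the $\tH_\mu$ with $c(\mu)<c(\la)$.

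Thus $S^\infty_\la$ is a multiple of $\tH_\la$. Its coefficient of $s_\la\Xq$ is $1$, so it equals $\hH_\la$.
\end{proof}

Now fix an irrational $w>0$. Let $r_1<\dots<r_k$ be the walls below $w$, and $r_{k+1}<r_{k+2}<\cdots$ those above it. Write
\[
S^w_\la=\sum_\mu U^w_{\la\mu}\,s_\mu\Xq=\sum_\mu B^w_{\la\mu}\,\hH_\mu .
\]
Propositions \ref{basic}(c), \ref{wall}, \ref{limit} and Theorem \ref{mac} give
\begin{equation}\label{prod}
a)\ \ U^w=R^{r_k}\cdots R^{r_1},\qquad\qquad b)\ \ (B^w)^{-1}=\cdots R^{r_{k+2}}R^{r_{k+1}},
\end{equation}
where the infinite product converges in powers of $q$.

\begin{proof}[Proof of Theorem \ref{nabla}]
The walls above $w+1$ are the walls above $w$ shifted by $1$. So \ref{period} and \ref{prod}~b) give $B^{w+1}_{\la\mu}=B^w_{\la\mu}T_\mu/T_\la$. This says that $T_\la S^{w+1}_\la=\nabla S^w_\la$. Formula \ref{nablam} follows from Proposition \ref{basic}(c).
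\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The series $S^w_\la$ has coefficients in $\ZZ[(qt)^{\pm1}][[q]]$, and the $s_\mu\Xq$ form a basis over this ring. So the entries of $U^w$ lie in it. By \ref{prod}~a) they have finitely many terms and $U^w$ is triangular. This is (S1). In particular the entries of $B^w$ are rational functions.

For a matrix $Y$ put $Y^{[w]}_{\la\mu}=q^{-w(c(\mu)-c(\la))}Y_{\la\mu}$. This is conjugation by a diagonal matrix, so it respects products. By \ref{R}, the matrix $(R^r)^{[w]}$ is the identity plus terms with positive powers of $q$ if $r>w$, and the identity plus terms with negative powers of $q$ if $r<w$.

By \ref{prod}~b) it follows that $(B^w)^{[w]}$ tends to the identity as $q\to0$.

For the other limit write $B^w=U^wB^0$, where $s_\la\Xq=\sum_\mu B^0_{\la\mu}\hH_\mu$. By \ref{prod}~a), the matrix $(U^w)^{[w]}$ tends to the identity as $q\to\infty$. By \ref{prod}~b), applied to a slope below $1/n$, the triangular matrix $B^0$ tends to the identity as $q\to0$. It is unchanged by $(q,t)\to(1/q,1/t)$, because of \ref{hat} and the identity $P_\nu(q,t)=P_\nu(1/q,1/t)$ of \cite[VI, (4.14)]{Ma}. So $B^0$ also tends to the identity as $q\to\infty$. Since $w>0$, so does $(B^0)^{[w]}$. This proves (S2).
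\end{proof}

\section{From parking tableaux to parking functions: consequences and open problems}

Formulas \ref{nablam} and \ref{prod}~a) factor $\nabla$ itself. We have $\nabla s_\la\Xq=T_\la\sum_\mu U_{\la\mu}s_\mu\Xq$, where
\begin{equation}\label{farey}
U=R^{1}\cdots R^{1/(n-1)}R^{1/n}
\end{equation}
is the product over the Farey fractions of order $n$ in $(0,1]$. Each factor is computed from the finite matrix $M$ of Proposition \ref{madm}.

Gorsky and Negu\c t \cite{GN} conjectured that the change of stable basis at a wall of denominator $b$ is the Leclerc--Thibon involution \cite{LT} of the Fock space of $U_v(\widehat{\mathfrak{gl}}_b)$. Kononov and Smirnov \cite{KS} derived this from three dimensional mirror symmetry. Theorem \ref{main} and Proposition \ref{wall} show that the change of basis is $A$, up to a diagonal conjugation. For $b\ge 2$ the $m_\la$ are the graded characters of Webster's cell modules, and his categorification theorem \cite{We} identifies $A$ with that involution, up to the usual choices of convention. This gives another route to the conjecture. We have not used this identification anywhere.

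The phenomenon observed in \cite{GHX}, that identities survive when the cars are prescribed, is at work in both halves of our proof. Proposition \ref{wall} holds separately for each multiset $D$ of positions and cars. The series $G(u)$ in \ref{G} refine $\hH_\la$ by prescribing the diagonal of each car. The proof of Proposition \ref{rot} shows that they can be characterized without symmetric functions.

\begin{theorem}
Up to a scalar, $G$ is the only $\QQ(v)((q))$-valued function on the words on the contents of $\la$ that satisfies \ref{R1}, \ref{R2} and \ref{rotf}.
\end{theorem}

These refinements go in the direction of the quasisymmetric Macdonald theory proposed at the end of \cite{GHX}. They do not complete it, since we have not constructed analogs of the operators $C_a$.

\begin{problem}
Construct operators, acting on these refinements, that lift the $C_a$ and satisfy their commutation relations.
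\end{problem}

Since $e_n[X(1-q)]=(1-q)\sum_{k=0}^{n-1}(-q)^ks_{(k+1,1^{n-k-1})}$, Theorem \ref{nabla} gives, for irrational $w\in(1,1+\frac1n)$,
\begin{equation}\label{en}
\nabla e_n=(1-q)\sum_{k=0}^{n-1}(-q)^k\,T_{(k+1,1^{n-k-1})}\,S^w_{(k+1,1^{n-k-1})}.
\end{equation}
The LLT polynomials on the right have parameter $qt$, whereas those in the shuffle theorem have parameter $q$ or $t$.

\begin{problem}
Find a sign reversing involution that reduces \ref{en} to the sum over parking functions, and refine it by diagonal compositions.
\end{problem}

Finally, the right hand side of \ref{macf} makes sense when the $z_c$ are independent variables. For a cell $x$, let $z(x)$ be the product of the $z_c$ over the contents in the hook of $x$.

\begin{problem}
Decide whether this series, multiplied by $\prod_{x\in\la}(1-z(x))$, is always a Schur positive Laurent polynomial in $qt$ and the $z_c$. By Theorem \ref{mac}, this would refine Macdonald positivity by one parameter for each diagonal.
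\end{problem}

\begin{thebibliography}{99}

\bibitem{BHMPS1} J. Blasiak, M. Haiman, J. Morse, A. Pun and G. Seelinger, \emph{A shuffle theorem for paths under any line}, Forum Math. Pi 11 (2023).

\bibitem{BHMPS2} J. Blasiak, M. Haiman, J. Morse, A. Pun and G. Seelinger, \emph{Dens, nests and the Loehr--Warrington conjecture}, arXiv:2112.07070.

\bibitem{CM1} E. Carlsson and A. Mellit, \emph{A proof of the shuffle conjecture}, J. Amer. Math. Soc. 31 (2018).

\bibitem{CM2} E. Carlsson and A. Mellit, \emph{A combinatorial formula for the nabla operator}, arXiv:2012.07773.

\bibitem{Ga} E. Gansner, \emph{The Hillman--Grassl correspondence and the enumeration of reverse plane partitions}, J. Combin. Theory Ser. A 30 (1981).

\bibitem{GHX} A. Garsia, A. Hicks and G. Xin, \emph{A proof of the functional equation conjecture}, arXiv:1806.03221.

\bibitem{GN} E. Gorsky and A. Negu\c t, \emph{Infinitesimal change of stable basis}, Selecta Math. 23 (2017).

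\bibitem{Gr} S. Griffeth, \emph{Orthogonal functions generalizing Jack polynomials}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{GH} I. Grojnowski and M. Haiman, \emph{Affine Hecke algebras and positivity of LLT and Macdonald polynomials}, manuscript (2007).

\bibitem{HHL} J. Haglund, M. Haiman and N. Loehr, \emph{A combinatorial formula for Macdonald polynomials}, J. Amer. Math. Soc. 18 (2005).

\bibitem{HHLRU} J. Haglund, M. Haiman, N. Loehr, J. Remmel and A. Ulyanov, \emph{A combinatorial formula for the character of the diagonal coinvariants}, Duke Math. J. 126 (2005).

\bibitem{KT} O. Kivinen and M.-T. Trinh, \emph{The Hilb-vs-Quot conjecture}, preprint (2023).

\bibitem{KR} A. Kleshchev and A. Ram, \emph{Homogeneous representations of Khovanov--Lauda algebras}, J. Eur. Math. Soc. 12 (2010).

\bibitem{KS} Y. Kononov and A. Smirnov, \emph{Pursuing quantum difference equations II: 3D mirror symmetry}, Int. Math. Res. Not. (2023).

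\bibitem{Le} B. Leclerc, \emph{Dual canonical bases, quantum shuffles and $q$-characters}, Math. Z. 246 (2004).

\bibitem{LT} B. Leclerc and J.-Y. Thibon, \emph{Canonical bases of $q$-deformed Fock spaces}, Int. Math. Res. Not. (1996).

\bibitem{Ma} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem{Me} A. Mellit, \emph{Toric braids and $(m,n)$-parking functions}, Duke Math. J. 170 (2021).

\bibitem{Ne} A. Negu\c t, \emph{The $m/n$ Pieri rule}, Int. Math. Res. Not. (2016).

\bibitem{ORS} A. Oblomkov, J. Rasmussen and V. Shende, \emph{The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link}, Geom. Topol. 22 (2018).

\bibitem{Ok} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem{Sm} A. Smirnov, \emph{Elliptic stable envelope for Hilbert scheme of points in the plane}, Selecta Math. 26 (2020).

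\bibitem{We} B. Webster, \emph{Rouquier's conjecture and diagrammatic algebra}, Forum Math. Sigma 5 (2017).

\end{thebibliography}

\end{document}
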